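\documentclass[a4paper,12pt]{amsart}

\usepackage{amsmath}
\usepackage{mathtools}
\usepackage{amssymb}
\usepackage{enumitem}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dlog}{dlog}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathcal{T}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}

\title[The Elekes--R\'onyai problem over the rationals]{The Elekes--R\'onyai problem over the rational numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{expanding polynomial, rational point, variety of general type}

\begin{document}
\begin{abstract}
We determine the polynomials $f\in\Q[x,y]$ that take $\gg_{f,\epsilon}(|A||B|)^{1-\epsilon}$ values on $A\times B$ for all large finite sets $A,B\subset\Q$, and so prove Elekes's expansion conjecture over $\Q$. The proof assembles many solutions of $f(x,y)=f(x',y')$ into a point on a variety of general type, and then applies the recent uniform Bombieri--Lang theorem of Alp\"oge et al.
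\end{abstract}

\maketitle

\section{Introduction}
Given a polynomial $f$ in two variables and finite sets of numbers $A$ and $B$, consider the set of values
\[f(A,B)\coloneqq\{f(a,b):a\in A,\ b\in B\}.\]
We call $f$ \emph{special} if it has the form $h(p(x)+q(y))$ or $h(p(x)q(y))$ for polynomials $h,p,q$ in one variable. For such $f$, arithmetic and geometric progressions give real sets with $|A|=|B|=n$ and $|f(A,B)|\ll n$. Elekes and R\'onyai~\cite{ER} proved that this happens for no other polynomial. Elekes predicted that much more is true (see~\cite[Section~4.1]{Matousek} and the survey~\cite{deZeeuw}). We state the conjecture for rational numbers.

\begin{conjecture}[Elekes]\label{conj:Elekes}
Suppose that $f\in\Q[x,y]$ is not special, and let $\epsilon>0$. Then $|f(A,B)|\gg_{f,\epsilon} n^{2-\epsilon}$ for all $A,B\subset\Q$ with $|A|=|B|=n$.
\end{conjecture}

The conjecture was originally made over $\R$, where it has recently been disproved using sets in number fields of unbounded degree~\cite{Pohoata}. In the positive direction, Raz, Sharir and Solymosi~\cite{RSS} obtained the exponent $\frac43$. To our knowledge, the best exponent in the literature for general $f$ is the following, even for sets of integers.

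\begin{theorem}[Solymosi--Zahl~\cite{SZ}]
Suppose that $f\in\R[x,y]$ is not special. Then $|f(A,B)|\gg_f n^{3/2}$ for all $A,B\subset\R$ with $|A|=|B|=n$.
\end{theorem}

Uniform bounds for rational points have long been known to bear on such questions; see for example~\cite{AABL,SS}. If the curves $f(x,y)=z$ have genus at least $2$, then Conjecture~\ref{conj:Elekes} follows at once from the uniform bound that Caporaso, Harris and Mazur~\cite{CHM} derived from the Bombieri--Lang conjecture. This argument says nothing about the basic examples
\[x^2+xy,\qquad x^2+xy+y^2,\qquad x+(x-y)^2,\]
whose level curves have infinitely many rational points. We will treat all polynomials by working with varieties of large dimension. Our only Diophantine input is the following theorem.

\begin{theorem}[Alp\"oge et al.~\cite{UBL}]\label{thm:UBL}
For every $d\geq1$ there is a constant $C_d$ with the following property. Let $n\leq d$, and let $Y\subseteq\overline{\Q}^{\,n}$ be cut out by polynomials of degree at most $d$. Then $Y\cap\Q^n$ is contained in a union of at most $C_d$ irreducible closed subsets of $Y$. Each of these is cut out by polynomials of degree at most $C_d$, and is either a point or a positive-dimensional variety that is not of general type.
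\end{theorem}

We take this statement from Ben-Porath~\cite[Theorem~2.16]{BenPorath}. Its proof is available as a Lean formalisation~\cite[Remark~2.17]{BenPorath}. We use it as a black box and have not checked it independently. It enters only in Section~\ref{sec:count}.

Call $f$ \emph{exceptional} if it has one of the forms
\begin{equation}\label{eq:exceptional}
h(x+q(y)),\qquad h(q(x)+y),\qquad h\big((x-\alpha)^a(y-\beta)^b\big),
\end{equation}
where $h,q$ are complex polynomials, $\alpha,\beta\in\C$ and $a,b\geq1$. Our main theorem is as follows.

\begin{theorem}\label{theorem:main}
Suppose that $f\in\Q[x,y]$ is not exceptional, and let $\epsilon>0$. Then for all finite sets $A,B\subset\Q$ with $|A|,|B|>\deg f$, we have
\[|f(A,B)|\gg_{f,\epsilon}(|A||B|)^{1-\epsilon}.\]
\end{theorem}

Every exceptional polynomial is special, so Theorem~\ref{theorem:main} implies Conjecture~\ref{conj:Elekes}. The list~\eqref{eq:exceptional} cannot be shortened. Indeed, if $f\in\Q[x,y]$ is non-constant and we normalise $q(0)=0$, then $q,\alpha,\beta$ are determined by $f$ and hence rational. For the first form, take $A=\{1,\dots,n^{e}\}$ and $B=\{1,\dots,n\}$ with $e=\max\{1,\deg q\}$, so that $|f(A,B)|\ll n^e$. The second form is symmetric. For the third, take $A-\alpha=B-\beta=\{2,4,\dots,2^n\}$. The $\epsilon$ cannot be removed either, as $x^2+y^2$ shows on $A=B=\{1,\dots,n\}$.

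A positive definite binary quadratic form is never exceptional. This gives a nearly optimal answer, for rational points, to Purdy's problem on distances between two lines (see~\cite{deZeeuw}).

\begin{corollary}
Fix two non-parallel lines in the plane that are defined over $\Q$. If $A$ is a finite set of rational points on the first and $B$ is a finite set of rational points on the second, then there are $\gg_\epsilon(|A||B|)^{1-\epsilon}$ distinct distances between $A$ and $B$.
\end{corollary}

The proof of Theorem~\ref{theorem:main} goes as follows. If $f(A,B)$ is small, then a typical pair $(x,y)\in A\times B$ can be replaced in many ways by a pair $(x',y')$ with the same value of $f$. We make such a replacement at every vertex of a graph that covers a square grid. The number of choices grows with the area of the grid, while the number of possible boundary values grows only with its perimeter. So many configurations share their boundary values. This will contradict Theorem~\ref{thm:UBL} once we know that the configurations with generic boundary values form a variety of general type.

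In Section~\ref{sec:orders} we recall how to measure a differential form at a valuation. In Section~\ref{sec:threefold} we construct forms on the threefold $f(x,y)=f(x',y')$ and study the valuations at which they are as singular as possible. This is where the list~\eqref{eq:exceptional} arises. In Section~\ref{sec:grids} we multiply these forms together over the graph, and in Section~\ref{sec:gentype} we show that they give varieties of general type when the graph has large girth. The counting is carried out in Section~\ref{sec:count}.

\section{Logarithmic orders of differential forms}\label{sec:orders}
In this section all fields are finitely generated over $\C$. By a \emph{valuation} we mean either the trivial valuation or a positive multiple of $\ord_E$, where $E$ is a prime divisor on a smooth model. The restriction of a valuation to a subfield is again of this kind, by Abhyankar's inequality. Our valuations are integer-valued, except when we extend them to a finite extension in an auxiliary step.

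Let $v$ be a valuation on $L$ with ring $\mathcal O_v$, and let $L/K$ have transcendence degree $r$. Write $\Lambda(L/K)$ for the $\mathcal O_v$-submodule of $\Omega_{L/K}$ generated by the forms $\dlog h=dh/h$ with $h\in L^\times$. We will see that it is free of rank $r$. A \emph{pluriform} of weight $N$ on $L/K$ is a non-zero element $\eta$ of $(\bigwedge^r\Omega_{L/K})^{\otimes N}$. Write $\eta=h\xi^{\otimes N}$, where $\xi$ generates $\bigwedge^r\Lambda(L/K)$, and define
\[\lambda(\eta)=\lambda_v(\eta)\coloneqq v(h)/N.\]
This is the weight function of~\cite{MN,Temkin}. It does not change when $\eta$ is replaced by a tensor power. We raise pluriforms to a common weight without comment before taking wedge products.

\begin{lemma}\label{lemma:orders}
The following hold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $\omega$ is a pluriform on $K/K_0$ and $\eta$ is a pluriform on $L/K$, then $\lambda(\omega\wedge\eta)=\lambda(\omega)+\lambda(\eta)$. In particular $\lambda$ is unchanged by finite extensions.
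\item Suppose that $K\subseteq K'$ and that $LK'/K'$ has the same transcendence degree as $L/K$. For any valuation on $LK'$, the value of $\lambda(\eta)$ on $LK'/K'$ is at least its value on $L/K$.
\item If $v=e\ord_E$ for a prime divisor $E$ on a smooth model of $L$ over $K$, then $\lambda(\eta)=e(1+\ord_E(\eta)/N)$.
\item If $L=\C(s,t)$ and $\lambda(\dlog s\wedge\dlog t)=0$, then $v$ is monomial in $s,t$. That is, the valuation of a polynomial in $s,t$ is the least valuation of its terms.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $v$ is a multiple of $\ord_E$. Then $\Lambda(L/\C)$ is the stalk of $\Omega^1(\log E)$ at the generic point of $E$. Take any $t_0$ with $v(t_0)\neq0$, and any units $t_1,t_2,\dots$ whose residues form a transcendence basis of the residue field. Since we are in characteristic zero, the forms $\dlog t_i$ are a basis of $\Lambda(L/\C)$.

Such a system of elements for a subfield can be extended to one for $L$ (omit $t_0$ for a subfield on which $v$ is trivial). The added elements give a basis of the relative module. This proves freeness, (i) and (iii). For (ii), note that $\Lambda(L/K)$ maps into $\Lambda(LK'/K')$. For (iv), make an invertible monomial substitution so that $v(t)=0$. Then $\dlog s\wedge\dlog t$ is a generator only if $v(s)\neq0$ and the residue of $t$ is transcendental, and in that case $v$ is monomial.
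\end{proof}

We say that a variable $x$ is \emph{marked} by $v$ if $v$ is non-trivial on $\C(x)$. If $x$ is unmarked, then $\lambda(dx)=0$. If $v(x)<0$, then $\lambda(dx)=v(x)$. If $v(x-x_0)>0$ for some $x_0\in\C$, then $\lambda(dx)=v(x-x_0)$.

For algebraically independent $x,y$, define
\[\Delta(x,y)\coloneqq\lambda(dx\wedge dy)-\lambda(dx)-\lambda(dy),\]
where the three terms are computed on $\C(x,y)$, $\C(x)$ and $\C(y)$. By Lemma~\ref{lemma:orders}, $\Delta(x,y)$ is a non-negative integer. If $x$ and $y$ are unmarked but $v$ is non-trivial on $\C(x,y)$, then $v$ comes from a curve in the affine plane, so
\begin{equation}\label{eq:Delta}
\Delta(x,y)=\lambda(dx\wedge dy)\geq1.
\end{equation}

\section{The threefold $f(x,y)=f(x',y')$}\label{sec:threefold}
In Sections~\ref{sec:threefold}--\ref{sec:gentype} we fix a non-exceptional $f\in\C[x,y]$ whose generic fibre $f=z$ is geometrically irreducible. In particular $f$ involves both variables. Let $X$ be the irreducible threefold
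\[X: f(x,y)=f(x',y'),\]
and write $z$ for the common value of the two sides.

Picture the variables as the edges at a vertex of a square grid, with $x$ on the left, $x'$ on the right, $y$ below and $y'$ above. A \emph{corner} is one of the pairs
\[\{x,y\},\qquad\{x',y'\},\qquad\{x,y'\},\qquad\{x',y\}.\]
The complement of a corner $P$ is the \emph{opposite} corner $\overline P$. The field $\C(X)$ is the function field of an affine plane curve $X_P$ over $\C(P)$, with coordinates $\overline P$. Until Section~\ref{sec:count} we assume that
\begin{equation}\label{eq:genus}
\text{the geometric components of each $X_P$ have genus at most $1$.}
\end{equation}

A place at infinity of $X_P$ marks both variables of $\overline P$. For $P=\{x,y'\}$ this holds because $y$ and $x'$ have the same poles. For $P=\{x,y\}$, if $y'$ has a pole and $x'$ does not, then the value of $x'$ is a root of the leading coefficient of $f$ in its second variable, and so lies in $\C$. The other cases are symmetric.

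\subsection{Forms on the curves $X_P$}
Suppose that $X_P$ is geometrically irreducible. If it has genus $0$ and $n\geq2$ geometric places at infinity, choose a parameter $t$ over a finite extension of $\C(P)$, so that these places are $t=p_1,\dots,p_n$. Set
\[\eta_P\coloneqq\prod_{i\neq j}\dlog\frac{t-p_i}{t-p_j}.\]
If it has genus $1$, choose a Weierstrass model $s^2=g(t)$ over a finite extension, with $g$ a monic cubic, and set
\[\eta_P\coloneqq\operatorname{disc}(g)\,(dt/s)^{\otimes12}.\]
These do not depend on the choices made, so they descend to pluriforms on $\C(X)/\C(P)$. They have poles only at places at infinity.

\begin{lemma}\label{lemma:eta}
We have $\lambda(\eta_P)\geq0$ for every valuation $v$ on $\C(X)$. If the genus is $1$ or $n\geq3$, then $\lambda(\eta_P)>0$ for every non-trivial $v$ that is trivial on $\C(P)$.
\end{lemma}

\begin{proof}
In genus $0$ the first claim is immediate from the definition of $\lambda$. In genus $1$, extend $v$ and take $g(t)=t(t-1)(t-\mu)$ with $v(\mu)\geq0$, so that $v(\operatorname{disc} g)\geq0$. One of $t$ and $t-1$ has valuation at most $0$. So we can label the roots $e_1,e_2,e_3$ of $g$ with $v(t-e_3)\leq0$, and the claim follows from
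\[(dt/s)^{\otimes2}=(t-e_3)^{-1}\dlog(t-e_1)\dlog(t-e_2).\]
The second claim follows from Lemma~\ref{lemma:orders}(iii). Indeed, $\eta_P$ has no poles in genus $1$, and in genus $0$ the order of each pole is $2/n$ times the weight.
\end{proof}

We divide into three cases according to the generic fibre of $f$.
\begin{enumerate}[label=(\textbf{C\arabic*})]
\item\label{C1} It has genus $1$, or genus $0$ and at least three places at infinity.
\item\label{C2} It has genus $0$ and two places at infinity.
\item\label{C3} It has genus $0$ and one place at infinity.
\end{enumerate}
In cases~\ref{C1} and~\ref{C2} we fix $P=\{x,y\}$. In case~\ref{C3} we fix $P=\{x,y'\}$, and we must check that $\eta_P$ and $\eta_{\overline P}$ are defined.

By the Abhyankar--Moh--Suzuki theorem~\cite{AM,Suzuki}, in case~\ref{C3} the polynomial $f$ is a \emph{coordinate}, meaning that $\C[x,y]=\C[f,t]$ for some $t$. We note that
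\begin{equation}\label{eq:monic}
\begin{gathered}
\text{a coordinate of positive degree in $y$ has constant}\\
\text{leading coefficient in $y$, and likewise for $x$.}
\end{gathered}
\end{equation}
Otherwise its generic fibre would have a place at infinity over a root of that coefficient, and another over $x=\infty$. Since $f$ is not exceptional, its degrees $d_1,d_2$ in $x,y$ are therefore both at least $2$.

As $f$ has no critical points, $X$ is smooth, and hence so is $X_P$. This curve equates a polynomial of degree $d_1$ in $x'$ with a polynomial of degree $d_2$ in $y$. So it is geometrically irreducible, of genus
\[\tfrac12\big((d_1-1)(d_2-1)+1-\gcd(d_1,d_2)\big).\]
By~\eqref{eq:genus}, either the genus is $1$, or $d_1=d_2=2$ and $X_P$ is a conic with two places at infinity. The same holds for $X_{\overline P}$, as required.

From now on $P$ is the corner just chosen, and $N$ is the common weight of $\eta_P$ and $\eta_{\overline P}$.

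\begin{definition}
For a valuation $v$ on $\C(X)$, put $\kappa_P(v)\coloneqq\lambda(\eta_P)+\Delta(P)$, and define $\kappa_{\overline P}(v)$ in the same way. The \emph{excess} of $v$ is
\[e(v)\coloneqq\tfrac12\big(\kappa_P(v)+\kappa_{\overline P}(v)\big).\]
Let $d(v)$ be the number of marked variables among $x,y,x',y'$.
\end{definition}

Both $\kappa_P(v)$ and $\kappa_{\overline P}(v)$ are non-negative elements of $\frac1N\Z$.

\begin{lemma}\label{lemma:excess}
If $v$ is non-trivial, then $e(v)\geq1-\frac12d(v)$.
\end{lemma}

\begin{proof}
We may assume that $d(v)\leq1$. Suppose that neither variable of $P$ is marked. If $v$ is non-trivial on $\C(P)$, then $\Delta(P)\geq1$ by~\eqref{eq:Delta}. Otherwise $v$ comes from a place of $X_P$. This place is not at infinity because $d(v)\leq 1$, so $\lambda(\eta_P)\geq1$ by Lemma~\ref{lemma:orders}(iii). Either way $\kappa_P(v)\geq1$. The same argument applies to $\overline P$. Finally, $2-d(v)$ of the two corners $P,\overline P$ contain no marked variable.
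\end{proof}

\subsection{Valuations with no excess}
Call a corner $Q$ \emph{strict} if $e(v)>0$ for every non-trivial valuation $v$ that marks neither variable of $Q$.

\begin{lemma}\label{lemma:strict}
After possibly interchanging $x$ and $y$ and making an affine change of each variable, one of the following holds.
\begin{enumerate}[label=\textup{(\textbf{S\arabic*})}]
\item\label{S1} There is a strict corner.
\item\label{S2} Every non-trivial valuation with $e(v)=0$ has the following two properties. If $x$ and $y$ are unmarked, then $v(x')>0$. If $v(x)>0$, then $v(y)<0$.
\end{enumerate}
\end{lemma}

\begin{proof}
In case~\ref{C1}, and in case~\ref{C3} when $X_P$ has genus $1$, the corner $P$ is strict by~\eqref{eq:Delta} and Lemma~\ref{lemma:eta}.

\medskip
\noindent\emph{Case~\ref{C3} with $d_1=d_2=2$.}
The generic fibre of $f$ is parametrised by two quadratic polynomials, so it is a parabola. Hence
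\[f=c_2t^2+c_1t+c_0+c_3x,\qquad t=y-cx,\qquad cc_2c_3\neq0.\]
Put $t'=y'-cx'$ and $\Theta=dx\wedge dy\wedge dt'$. Up to a constant factor, $\Theta$ is the Poincar\'e residue form of the hypersurface $X$. On each of the conics $X_P$ and $X_{\overline P}$ it induces a form with simple poles at the two places at infinity and no other poles. The residues lie in $\C$, because the quadratic parts of the conics have constant coefficients. So $\eta_P$ and $\eta_{\overline P}$ are constant multiples of the squares of these forms, and Lemma~\ref{lemma:orders}(i) gives
\[2e(v)=2\lambda(\Theta)-\lambda(dx)-\lambda(dy)-\lambda(dx')-\lambda(dy').\]

We show that $\{x,y\}$ is strict. Let $v$ be non-trivial with $x,y$ unmarked, so that $v(z)\geq0$ and $v(t)\geq0$. By Lemma~\ref{lemma:excess} we may assume that $x'$ and $y'$ are marked.

If $v(t')<0$, then $\lambda(dx')=\lambda(dy')=2v(t')$ and $\lambda(\Theta)\geq v(t')$, so $e(v)\geq-v(t')>0$. If $v(t')\geq0$, then $x',y'\in\mathcal O_v$, so $\lambda(dx')$ and $\lambda(dy')$ are positive. In this case we use that $\Theta$ is a constant multiple of $dx'\wedge dy'\wedge dt$. This gives $\lambda(\Theta)\geq\lambda(dx')+\lambda(dy')$, and again $e(v)>0$.

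\medskip
\noindent\emph{Case~\ref{C2}.}
By a theorem of Saito~\cite{Saito} (see also~\cite{MS}), after an affine change of $z$ we can write
\[f=u^as^b,\qquad s=u^lt+p(u),\qquad\C[x,y]=\C[u,t].\]
Here $a,b$ are coprime positive integers, and either $l=0$ and $p=0$, or $\deg p<l$ and $p(0)\neq0$. The form $\eta_{\overline P}$ is a constant multiple of $(\dlog u)^{\otimes2}$, and $\eta_P$ is the same form in the primed variables.

Call a valuation on $\C(x,y)$ \emph{flat} if $\Delta(x,y)=0$ and $\lambda(\dlog u)=0$ on $\C(x,y)/\C(z)$. By Lemma~\ref{lemma:orders}(i), the second condition says that
\begin{equation}\label{eq:flat}
\lambda(\dlog u\wedge\dlog s)=\lambda(\dlog z).
\end{equation}
By Lemma~\ref{lemma:orders}(ii), if $e(v)=0$ then the restrictions of $v$ to $\C(x,y)$ and to $\C(x',y')$ are both flat.

Suppose first that $u$ involves both $x$ and $y$, and that $t$ does too if $l=0$. We show that $\{x,y'\}$ is strict. If it is not, then by Lemma~\ref{lemma:excess} there is a valuation with no excess that marks exactly $y$ and $x'$. So the valuations of some lines $y=y_0$ and $x=x_0$ are both flat, where $x_0,y_0\in\C\cup\{\infty\}$.

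The only components of fibres of $f$ that are isomorphic to the affine line are $u=0$, and $t=0$ when $l=0$. So if $y_0$ were finite, then $f$ would be non-constant on the line $y=y_0$. This line would then define a place of the generic fibre that is not at infinity, and such a place is not flat by Lemma~\ref{lemma:orders}(iii). Hence $y_0=\infty$.

By~\eqref{eq:flat} and Lemma~\ref{lemma:orders}(iv), the valuation $-\deg_y$ is monomial in $u,s$. If $t$ had positive degree in $y$, then by~\eqref{eq:monic} both $u$ and $s$ would have positive degree and constant leading coefficient in $y$. The leading terms of some binomial $u^i-cs^j$ would then cancel, which is impossible. So $t\in\C[x]$. The same argument for $x_0$ gives $t\in\C[y]$, a contradiction.

In the remaining case we may assume by symmetry that $u=x$. Then $t-cy\in\C[x]$ for some $c\neq 0$. After an affine change of $y$, we obtain
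\[f=x^{a_1}(y+r(x))^b,\qquad a_1=a+lb.\]
Here $r$ is a Laurent polynomial with no constant term, and $r\neq0$ because $f$ is not exceptional. Every exponent $k$ occurring in $r$ satisfies $k\geq-l$, so
\begin{equation}\label{eq:positive}
a_1+kb>0.
\end{equation}

We claim that a flat valuation is monomial in $x,y$ and satisfies
\begin{equation}\label{eq:cone}
v(y)\leq kv(x)\quad\text{for every exponent $k$ of $r$.}
\end{equation}
We cannot have $v(x-x_0)>0$ with $x_0\in\C^\times$, since this would give $\lambda(\dlog x)>0$. As $\Delta(x,y)=0$, Lemma~\ref{lemma:orders}(iv) shows that $v$ is monomial in $x$ and $y-y_0$ for some $y_0\in\C$. We can take $y_0=0$ unless $v(y-y_0)>0$. Now~\eqref{eq:flat} reads
\[v(y-y_0)-v(y+r(x))=\lambda(\dlog z).\]

Suppose that both sides are positive. Then $z$ is a unit with residue in $\C^\times$. Also $v(y+r(x))=v(y_0+r(x))=kv(x)$, where $k$ is $0$ or an exponent of $r$. So $v(x)=0$ by~\eqref{eq:positive}. The residue of $z$ is then $x^{a_1}(y_0+r(x))^b$, which is not constant, a contradiction.

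Therefore both sides vanish, and $v(y-y_0)\leq v(y_0+r(x))$. If $y_0\neq0$, then the left side of this inequality is positive and the right side is not. So $y_0=0$, and the claim follows.

Now let $v$ be a non-trivial valuation on $\C(X)$ with $e(v)=0$. By the claim, a variable is marked exactly when its valuation is non-zero. At least two variables are marked, and~\eqref{eq:cone} holds for both $(x,y)$ and $(x',y')$. Computing $v(z)$ in two ways gives
\begin{equation}\label{eq:conserve}
a_1v(x)+bv(y)=a_1v(x')+bv(y').
\end{equation}

Fix an exponent $k$ of $r$. Suppose that $k>0$. If $x$ and $y'$ are unmarked, then $v(y)\leq0\leq v(x')$ by~\eqref{eq:cone}, and~\eqref{eq:conserve} forces $v(y)=v(x')=0$. This is impossible, so $\{x,y'\}$ is strict.

Suppose that $k<0$. If $x$ and $y$ are unmarked, then~\eqref{eq:cone} and~\eqref{eq:conserve} give $(a_1+kb)v(x')\geq0$. Since $x'$ is marked, $v(x')>0$. The second part of~\ref{S2} follows from~\eqref{eq:cone}.
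\end{proof}

\begin{lemma}\label{lemma:place}
There are a corner $Q$ and a place $E$ of $X_Q$ whose valuation $v$ satisfies $d(v)=2$ and $e(v)>0$.
\end{lemma}

\begin{proof}
Under~\ref{S1}, take a strict corner and any place at infinity. Under~\ref{S2}, take $Q=\{x,y\}$ and a pole of $x'$.
\end{proof}

\section{Configurations on covers of a grid}\label{sec:grids}
Fix $w\geq 2$, and consider the square grid with $w\times w$ vertices. Attach $4w$ \emph{boundary edges} around the outside, so that every vertex has a left, right, lower and upper edge. Let $\Gamma$ be a finite covering graph of this grid, say of degree $m$. It has $mw^2$ vertices and $4mw$ boundary edges. Each vertex inherits a row, a column and four directions from the grid. Since free groups are residually finite, there are such covers of arbitrarily large girth.

Assign a variable to each edge. At each vertex $j$ impose the equation
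\[f(x_j,y_j)=f(x_j',y_j'),\]
where $x_j,x_j',y_j,y_j'$ are the variables on its left, right, lower and upper edges.

Each corner $Q$ orients the edges of $\Gamma$: the two edges $Q_j$ in the position $Q$ point into $j$, and the other two point out. This orientation has no directed cycles. We call the resulting partial order on the vertices the \emph{$Q$-order}, and we call the $2mw$ boundary edges that point inwards the \emph{$Q$-inputs}. A set of vertices is \emph{$Q$-closed} if it contains all predecessors of its elements. Every vertex lies in a $Q$-closed set of size at most $4^w$.

We single out one component $V$ of the solution set. Begin with the affine space whose coordinates are the $\{x,y\}$-inputs. Go through the vertices in an order compatible with the $\{x,y\}$-order. At the vertex $j$, adjoin a generic point $(x_j',y_j')$ of the curve $f(x'_j,y'_j)=f(x_j,y_j)$.

At each stage, the $2mw$ variables that have been introduced but not yet used as some $x_j$ or $y_j$ are algebraically independent, by induction. So each of these curves is a base change of the generic fibre of $f$, and is geometrically irreducible. We obtain an irreducible affine variety $V$ of dimension $2mw+mw^2$, which is defined over $\Q$ if $f$ is. The four variables at $j$ generate a copy $L_j$ of $\C(X)$ inside $\C(V)$.

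The field $\C(V)$ can be built in the same way from any corner $Q$. Start with the $Q$-inputs and adjoin the fields $L_j$ in any order compatible with the $Q$-order. Each step raises the transcendence degree by at most $1$. Comparing with $\dim V$, we see that the $Q$-inputs are algebraically independent and that each step raises the transcendence degree by exactly $1$.

Let $\eta_{P,j}$ be the copy of $\eta_P$ on $L_j$. For a $P$-closed set $\T$, let $K_\T$ be the field generated by the $L_j$ with $j\in\T$. By the previous paragraph,
\[\omega_\T\coloneqq\bigwedge_{t}dt\wedge\bigwedge_{j\in\T}\eta_{P,j}\]
is a pluriform on $K_\T/\C$, where $t$ runs over the $P$-inputs at vertices of $\T$. Write $\omega_P$ for this form when $\T$ consists of all vertices, and define $\omega_{\overline P}$ in the same way.

For a valuation $v$ on $\C(V)$, let $v_j$ be its restriction to $L_j$. Let $K_0$ be the subfield generated by all the boundary variables.

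\begin{lemma}\label{lemma:forest}
Let $v$ be a valuation on $\C(V)$ that is trivial on $K_0$. Let $\T$ be a $P$-closed set that induces a forest in $\Gamma$. Then
\[\lambda(\omega_P)\geq\lambda(\omega_\T)\geq\sum_{j\in\T}\kappa_P(v_j).\]
The same holds with $\overline P$ in place of $P$.
\end{lemma}

\begin{proof}
We pass from $\omega_\T$ to $\omega_P$ by taking wedge products with differentials of unmarked variables and with forms $\eta_{P,j}$. By Lemmas~\ref{lemma:orders} and~\ref{lemma:eta}, no step decreases $\lambda$. This proves the first inequality.

We prove the second by induction on $|\T|$, the empty set being trivial. Let $j$ be a maximal element of $\T$, and write $P_j=\{t_1,t_2\}$. Since $\T$ induces a forest, we can split $\T\setminus\{j\}$ into two unions of connected components $\T_1$ and $\T_2$, so that each $t_i$ either comes from a vertex of $\T_i$ or is a boundary variable. Both sets are $P$-closed.

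Put $K_i=K_{\T_i}(t_i)$. Let $\omega_i=\omega_{\T_i}\wedge dt_i$ if $t_i$ is a boundary variable, and $\omega_i=\omega_{\T_i}$ otherwise. In both cases $\lambda(\omega_i)\geq\lambda(\omega_{\T_i})$. The fields $K_1$ and $K_2$ are algebraically independent, by the count of transcendence degrees above.

Write $\omega_i=dt_i\wedge\omega_i'$, where $\omega'_i$ is a pluriform on $K_i/\C(t_i)$. Applying Lemma~\ref{lemma:orders}(i) and (ii) to the tower $\C(t_1,t_2)\subseteq K_1(t_2)\subseteq K_1K_2$, we get
\[\begin{split}
\lambda(\omega_1\wedge\omega_2)&\geq\lambda(dt_1\wedge dt_2)+\lambda(\omega_1')+\lambda(\omega_2')\\
&=\Delta(t_1,t_2)+\lambda(\omega_1)+\lambda(\omega_2).
\end{split}\]
Since $\omega_\T=\pm\,\omega_1\wedge\omega_2\wedge\eta_{P,j}$, the same lemma gives
\[\lambda(\omega_\T)\geq\lambda(\omega_{\T_1})+\lambda(\omega_{\T_2})+\kappa_P(v_j).\]
This completes the induction.
\end{proof}

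\section{Fibres of general type}\label{sec:gentype}
We will prove the following.

\begin{theorem}\label{thm:gentype}
If the girth of $\Gamma$ is sufficiently large in terms of $f$ and $w$, then the geometric components of the generic fibre of the projection of $V$ to the boundary variables are of general type.
\end{theorem}

Here the generic fibre is taken over the image of the projection, and a point counts as being of general type.

Let $v$ be a valuation on $\C(V)$ that is trivial on $K_0$. Its \emph{support} is the set $\mathcal S$ of vertices $j$ for which $v_j$ is non-trivial. We call a vertex $j$ \emph{positive} if $e(v_j)>0$. Boundary edges are unmarked, so every marked edge joins two vertices of $\mathcal S$.

\begin{lemma}\label{lemma:near}
Every vertex of $\mathcal S$ is within distance $4w^2$ of a positive vertex.
\end{lemma}

\begin{proof}
Suppose that~\ref{S1} holds, and let $Q$ be a strict corner. Starting from the given vertex, move backwards in the $Q$-order along marked edges for as long as possible. After at most $2w$ steps we reach a vertex $j\in\mathcal S$ at which neither edge of $Q_j$ is marked. This vertex is positive.

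Suppose that~\ref{S2} holds. Move left or down along marked edges for as long as possible, reaching a vertex $j\in\mathcal S$ with $x_j,y_j$ unmarked. If $j$ is not positive, then $v(x_j')>0$. So the right edge of $j$ is marked, and it leads to a vertex $i\in\mathcal S$ with $v(x_i)>0$. If $i$ is not positive either, then $v(y_i)<0$, and we can move down from $i$.

Thus in at most $2w+2$ steps we have either met a positive vertex or reached a vertex of $\mathcal S$ in a lower row. The second alternative can occur fewer than $w$ times.
\end{proof}

Now define
\[\omega\coloneqq\omega_P\otimes\omega_{\overline P},\qquad\text{so that}\qquad\lambda(\omega)=\tfrac12\big(\lambda(\omega_P)+\lambda(\omega_{\overline P})\big).\]

\begin{lemma}\label{lemma:regular}
Suppose that the girth of $\Gamma$ is sufficiently large in terms of $N$ and $w$. Let $v$ be a non-trivial valuation on $\C(V)$ that is trivial on $K_0$. Then $\lambda(\omega)\geq1$. The inequality is strict if some positive vertex $j$ has $d(v_j)=2$.
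\end{lemma}

\begin{proof}
Suppose first that $\mathcal S$ is empty. Build $\C(V)$ in the $P$-order, and let $j$ be the first step at which $v$ becomes non-trivial. At this step $v$ is a place of a base change of $X_P$. It is not at infinity, because no variable is marked. So this step contributes at least $1$ to $\lambda(\omega_P)$, by Lemma~\ref{lemma:orders}(iii). All other steps contribute at least $0$. The same holds for $\overline P$, and hence $\lambda(\omega)\geq1$.

Suppose next that there are more than $4N$ positive vertices. By symmetry we may assume that $\kappa_P(v_j)\geq1/N$ for $2N+1$ vertices $j$. These lie in a $P$-closed set of size at most $(2N+1)4^w$, which induces a forest because the girth is large. Lemma~\ref{lemma:forest} gives $\lambda(\omega_P)>2$ and $\lambda(\omega_{\overline P})\geq0$, so $\lambda(\omega)>1$.

In the remaining case $\mathcal S$ is non-empty, and its size is bounded in terms of $N$ and $w$ by Lemma~\ref{lemma:near}. So $\mathcal S$ lies in a $P$-closed set that induces a forest, and also in a $\overline P$-closed set that induces a forest. By Lemmas~\ref{lemma:forest} and~\ref{lemma:excess},
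\[\lambda(\omega)\geq\sum_{j\in\mathcal S}e(v_j)\geq\sum_{j\in\mathcal S}\big(1-\tfrac12d(v_j)\big)=|\mathcal S|-\#\{\text{marked edges}\}\geq1.\]
The last step holds because the marked edges form a forest on $\mathcal S$. The second inequality is strict if some positive vertex has $d(v_j)=2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gentype}]
Let $F$ be a smooth projective variety over $K_0$ with function field $\C(V)$. Write $\omega=\omega_0\wedge\omega_F$, where $\omega_0$ is a pluriform on $K_0/\C$ and $\omega_F$ is a rational pluricanonical form on $F$. The valuation of any prime divisor of $F$ is trivial on $K_0$, so it satisfies $\lambda(\omega_F)=\lambda(\omega)$. By Lemmas~\ref{lemma:regular} and~\ref{lemma:orders}(iii), the divisor $D$ of $\omega_F$ is effective.

Let $R$ be the ring of rational functions on $F$ that are regular outside the support of $D$. Let $K'$ be the algebraic closure in $\C(V)$ of the fraction field of $R$. To show that $D$ is big, it suffices to show that $K'=\C(V)$.

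Take $Q$ and $E$ as in Lemma~\ref{lemma:place}. We prove that $L_j\subseteq K'$ by induction along the $Q$-order. The variables $Q_j$ lie in $K'$, since each of them lies in $K_0$ or in an earlier $L_i$. By the Riemann--Roch theorem, there is an element $h\in L_j$ whose only pole on the curve $X_Q$ is at $E$.

Let $v$ be the valuation of a prime divisor of $F$ that is not a component of $D$, and suppose that $v(h)<0$. If $v$ were trivial on $\C(Q_j)$, then $v_j$ would be a positive multiple of $\ord_E$. Lemma~\ref{lemma:regular} would then give $\lambda(\omega)>1$, making this divisor a component of $D$. So $v$ is non-trivial on $K'$, and hence on the fraction field of $R$. Since $v\geq0$ on $R$, some non-zero element of $R$ has positive valuation.

There are only finitely many such $v$. Multiplying together powers of the corresponding elements, we find a non-zero $r\in R$ with $rh\in R$. Therefore $h\in K'$. As $L_j$ is algebraic over $\C(Q_j)(h)$, this completes the induction.
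\end{proof}

\section{Counting configurations}\label{sec:count}

\subsection{Rational points in the fibres}
We use Theorem~\ref{thm:UBL} in the following form. Deductions of this kind go back to Abramovich and Voloch~\cite{AV}. The version here is essentially~\cite[Proposition~3.6]{BenPorath}, where the geometric step is credited to Davidson and Wooley.

\begin{lemma}\label{lemma:fibres}
Let $Y$ be a geometrically irreducible closed subvariety of affine space over $\Q$, and let $\pi$ be a coordinate projection. Suppose that the geometric components of the generic fibre of $\pi|_Y$ are of general type. Then there are a proper closed subset $Y'\subset Y$ and a constant $C$ such that every fibre of $\pi$ contains at most $C$ rational points of $Y\setminus Y'$.
\end{lemma}

\begin{proof}
Apply Theorem~\ref{thm:UBL} to each fibre. It suffices to show that the positive-dimensional subvarieties of bounded degree that lie in fibres and are not of general type do not have dense union in $Y$.

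Being of general type is a constructible condition in families, so these subvarieties form finitely many irreducible families. Suppose that one of them dominates $Y$. Cutting down its base, we may assume that its total space $\mathcal Z$ is generically finite over $Y$. Then the components of the generic fibre of $\mathcal Z\to\pi(Y)$ are of general type. But they are fibred by members of the family. This is impossible, since the general fibres of a fibration of a variety of general type are of general type.
\end{proof}

\subsection{Random configurations}
Let $f\in\Q[x,y]$ be non-exceptional. By Bertini's theorem (see~\cite[Chapter~3]{Schinzel}), we can write $f=h(f_0)$, where $f_0$ has geometrically irreducible generic fibre. The polynomial $f_0$ is unique up to an affine change, so we can take it to have rational coefficients. It is not exceptional, and $|f(A,B)|\geq|f_0(A,B)|/\deg h$. We may therefore assume that $f=f_0$.

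Suppose that Theorem~\ref{theorem:main} fails for $f$ and some $\epsilon>0$. Then there is a sequence of pairs $A,B$ with $|A|,|B|>\deg f$ such that
\begin{equation}\label{eq:small}
M\coloneqq|A||B|\to\infty\qquad\text{and}\qquad|f(A,B)|\leq M^{1-\epsilon}.
\end{equation}
Some $a\in A$ makes $f(a,y)$ non-constant, so $|f(A,B)|\geq|B|/\deg f$. Likewise $|f(A,B)|\geq|A|/\deg f$. Hence both $|A|$ and $|B|$ tend to infinity. All asymptotic notation below refers to this sequence.

Choose $(a,b)$ uniformly from $A\times B$. Then choose $(a',b')$ uniformly from the pairs in $A\times B$ with the same value of $f$. We call this \emph{resampling}. The pair $(a',b')$ is again uniform on $A\times B$. Writing $H$ for Shannon entropy, we have
\begin{equation}\label{eq:gain}
H(a',b'\mid a,b)=\log M-H(f(a,b))\geq\epsilon\log M.
\end{equation}

Given a graph $\Gamma$ as in Section~\ref{sec:grids}, define a random configuration $\mathbf c$ as follows. Choose the left boundary variables uniformly from $A$ and the lower boundary variables uniformly from $B$, all independently. Then go through the vertices in the $\{x,y\}$-order, obtaining $(x_j',y_j')$ by resampling $(x_j,y_j)$.

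At each stage, the $2mw$ values that have not yet been used are independent and uniform. In particular, every pair $(x_j,y_j)$ is uniform on $A\times B$. By~\eqref{eq:gain} and the chain rule,
\begin{equation}\label{eq:lower}
H(\mathbf c)\geq(mw+\epsilon mw^2)\log M.
\end{equation}

\begin{lemma}\label{lemma:generic}
Fix $\Gamma$ and a proper closed subset $V'\subset V$. Then $\mathbf c\in V\setminus V'$ with probability $1-o(1)$. The same holds for $(a,b,a',b')$ and any proper closed subset of $X$.
\end{lemma}

\begin{proof}
We follow the construction of $V$ one vertex at a time; the statement for $X$ is the case of a single vertex. At the start the claim holds because $|A|,|B|\to\infty$.

Let $V_1\to V_0$ be one step of the construction, and let $V_1'\subset V_1$ be a proper closed subset. Over some dense open subset of $V_0$, each fibre of $V_1$ is a whole level curve of $f$, and it meets $V_1'$ in $O(1)$ points. By induction, the values chosen so far lie in this open subset with probability $1-o(1)$. By~\eqref{eq:small}, the new pair is chosen uniformly from at least $M^{\epsilon/2}$ possibilities, except with probability at most $M^{-\epsilon/2}$. So it avoids those $O(1)$ points with probability $1-o(1)$.
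\end{proof}

\subsection{Comparison of entropies}
Let $Y$ and $\pi$ be as in Lemma~\ref{lemma:fibres}. Let $\mathbf y$ be a random rational point that takes $M^{O(1)}$ values and lies in $Y\setminus Y'$ with probability $1-o(1)$. Conditioning on this event gives
\begin{equation}\label{eq:upper}
H(\mathbf y)\leq H(\pi(\mathbf y))+o(\log M).
\end{equation}

Suppose first that~\eqref{eq:genus} fails for some corner $Q$. By Lemma~\ref{lemma:generic} we can apply~\eqref{eq:upper} to $\mathbf y=(a,b,a',b')$ and the projection of $X$ to $Q$. A corner consists of one element of $A$ and one of $B$, so the right side of~\eqref{eq:upper} is at most $(1+o(1))\log M$. The left side is at least $(1+\epsilon)\log M$ by~\eqref{eq:gain}, a contradiction.

So~\eqref{eq:genus} holds. Fix $w\geq2$ with $w>1/\epsilon$, and then fix a cover $\Gamma$ whose girth is large enough for Theorem~\ref{thm:gentype}. By Lemma~\ref{lemma:generic} we can apply~\eqref{eq:upper} to $\mathbf c$ and the projection of $V$ to the boundary variables. These consist of $2mw$ elements of $A$ and $2mw$ elements of $B$, so
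\[H(\mathbf c)\leq(2mw+o(1))\log M.\]
Since $\epsilon w>1$, this contradicts~\eqref{eq:lower}, and Theorem~\ref{theorem:main} follows.

\end{document}
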